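\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{MainTheorem}{Theorem~\ref{main}}
\newcommand{\para}{\par\medskip\noindent\refstepcounter{theorem}{\bf(\thetheorem)}\ }

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\divi}{div}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cO}{\mathcal O}
\newcommand{\fm}{\mathfrak m}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}

\title{Non-properness of the K-moduli of Fano varieties in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

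\begin{document}
\maketitle

\begin{abstract}
Let $k$ be an algebraically closed field of characteristic $p>0$. We construct a
K-stable Fano variety $Y$ over $k((\varpi))$ which has no K-semistable limit, even
after base change. More strongly, no $\QQ$-Gorenstein Fano degeneration of $Y$ is
normal and log canonical. The variety $Y$ is a quasi-smooth weighted hypersurface
of dimension $57p$. Thus the properness theorem for K-moduli fails in every positive
characteristic, and over $\ZZ$. We also construct K\"ahler--Einstein Fano orbifolds
over number fields whose only locally stable reduction at a prime above $p$ is not
normal. The examples are made from the ring of invariants of a finite group scheme
of order $p$ over a discrete valuation ring.
\end{abstract}

\section{Introduction}

In characteristic zero, K-polystable Fano varieties of a given dimension and volume
are parametrized by a projective scheme, the K-moduli space. It is separated by the
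work of Blum and Xu \cite{BX}. Its properness was proved by Blum, Halpern-Leistner,
Liu and Xu \cite{BHLX} together with Liu, Xu and Zhuang \cite{LXZ}, and a second
proof was given in \cite{BLXZ}. Properness means that a K-semistable Fano variety
over the fraction field of a discrete valuation ring extends, after a base change,
to a $\QQ$-Gorenstein family whose special fiber is again a K-semistable Fano variety.

In their list of open problems, Xu and Zhuang \cite[section~2]{XZ} ask whether the
K-moduli construction extends to positive characteristic, or to $\ZZ$. They point to
the lack of resolution of singularities and of the minimal model program as the
main obstacles.

For varieties with ample canonical class, the corresponding question has a negative
answer. Koll\'ar \cite{Kol2} proved that flat families of stable threefold pairs do
not form a proper moduli theory in any characteristic $p>0$. Posva \cite{Pos}
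obtained further stable families with non-$S_2$ special fibers from quotients by
$\alpha_p$. Non-normal purely log terminal centers had been found before by
Cascini--Tanaka \cite{CT} and Bernasconi \cite{Bern}. A canonically polarized
variety has at most one stable limit, so in that setting one bad family is enough.
A Fano variety may have many degenerations, and all of them have to be excluded.

In this paper we show that properness fails for K-moduli. Let $O$ be a complete
discrete valuation ring with fraction field $K$ and algebraically closed residue
field. By an {\em extension} $O\subset O'$ we mean a local inclusion of two such
rings. A {\em Fano variety} over $K$ is a geometrically integral, geometrically
normal and geometrically klt projective variety $Y$ with $-K_Y$ ample. A {\em Fano
model} of $Y$ is a normal flat projective $O$-scheme $\cY$ with generic fiber $Y$
such that $-K_{\cY}$ is $\QQ$-Cartier and ample. It is {\em locally stable} if
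$(\cY,\cY_0)$ is log canonical, where $\cY_0$ is the special fiber. We prove the
following.

\begin{MainTheorem}
Assume that the residue field of $O$ has characteristic $p>0$. If $K$ has
characteristic zero, assume that it contains a primitive $p$th root of unity. Then
there is a Fano variety $Y$ of dimension $57p$ over $K$, which is a quasi-smooth
hypersurface in a weighted projective space, such that the following hold for every
extension $O\subset O'$ with fraction field $K'$.
\begin{enumerate}
\item[\rm(1)] $\alpha(Y_{\bar K})\geq 10/9$. In particular, $Y$ is K-stable.
\item[\rm(2)] $Y_{K'}$ has exactly one locally stable Fano model over $O'$. Its
special fiber is integral, but does not satisfy Serre's condition $S_2$.
\item[\rm(3)] If $K$ has characteristic $p$, then no Fano model of $Y_{K'}$ has a
normal log canonical special fiber.
\end{enumerate}
\end{MainTheorem}

In (3), nothing is assumed about the log discrepancies of the total space. So (3)
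applies to the moduli functor of \cite{XZ}, whose singularity conditions are imposed
on the fibers, and shows that it fails the valuative criterion of properness in
every positive characteristic (Corollary~\ref{moduli}). In mixed characteristic we
prove only (1) and (2). Neither resolution of singularities nor the minimal model
program is used. We have not tried to minimize the dimension, and the theorem says
nothing about a fixed dimension and large $p$.

The model in (2) is a cyclic cover of $\Proj R$, where $R$ is a ring of invariants
whose formation does not commute with passage to the special fiber. The weights are
large compared with the Fano index, which makes the $\alpha$-invariant large, as in
Johnson--Koll\'ar \cite{JK}. The use of the $\alpha$-invariant to compare two models
follows Cheltsov \cite{Che}; see also \cite{BX}. To pass from (2) to (3) we need a
case of inversion of adjunction, which we prove by means of the Cartier operator.

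Section~2 collects the facts on log discrepancies and valuations that we need.
Section~3 contains the construction, the proof of the theorem, and its consequences.

\section{Preliminaries}

\para
Throughout, $O$ is a complete discrete valuation ring with uniformizer $\varpi$,
fraction field $K$, and algebraically closed residue field $k$ of characteristic
$p>0$. For $O$-algebras and their elements, a bar denotes reduction modulo $\varpi$.
Canonical sheaves of $O$-schemes are taken relative to $O$.

Let $X$ be a normal integral scheme, flat and of finite type over $O$ or over a
field. A {\em divisorial valuation} over $X$ is a positive multiple of $\ord_E$,
where $E$ is a prime divisor on a normal scheme which is birational and of finite
type over $X$. If $K_X+\Delta$ is $\QQ$-Cartier, then $A_{X,\Delta}(v)$ denotes the
log discrepancy \cite{Kol1}, extended homogeneously in $v$. For a rational section
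$\sigma$ of a line bundle on $X$, we compute $v(\sigma)$ using a trivialization at
the center of $v$. For sections of a $\QQ$-Cartier divisor we first pass to a power.

\para\label{alpha}
For a Fano variety $Y$ over an algebraically closed field,
\[
\alpha(Y)=\inf\frac{jA_Y(v)}{v(\sigma)},
\]
where $v$ is divisorial, $j\geq1$, and $0\neq\sigma\in H^0(Y,-jK_Y)$. We use the
valuative definitions: $Y$ is K-semistable if $\delta(Y)\geq1$, and K-stable if
$\delta(Y)>1$; see \cite{BJ} and \cite[section~2]{XZ}. We have
$\delta(Y)\geq\alpha(Y)$, because $\delta$ is defined by the average order of
vanishing and $\alpha$ by the maximal one. Over other fields, these notions refer to
the geometric fiber.

\para\label{Finv}
Let $W=\mathbb A^n_O$, with special fiber $W_0$. Then $A_{W,W_0}(w)>0$ for every
divisorial valuation $w$ which is not a multiple of $\ord_{W_0}$. We use the
following known form of inversion of adjunction. If $\Delta$ is an effective
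$\QQ$-divisor on $W$ not containing $W_0$, and $(W_0,\Delta|_{W_0})$ is strongly
$F$-regular at a closed point $P$, then $(W,W_0+\Delta)$ is purely log terminal at
$P$. See \cite{HW} and \cite{Sch} in characteristic $p$, and \cite{MSTWW} in mixed
characteristic.

\begin{lemma}\label{smooth}
Let $P\in W_0$ be a closed point, and $w$ a divisorial valuation over $W$ whose
center contains $P$. Let $g$ be a polynomial over $O$ with $\bar g\neq0$.
\begin{enumerate}
\item[\rm(1)] If $\bar g$ has total degree at most $e$, then
$w(g)\leq eA_{W,W_0}(w)$.
\item[\rm(2)] If $\bar g^{\,p-1}\notin\fm_P^{[p]}$, then $w(g)\leq A_{W,W_0}(w)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $\bar g(P)=0$. The $F$-pure threshold of $\bar g$ at $P$ is at
least the reciprocal of its multiplicity, hence at least $1/e$ in case (1). In case
(2) it is $1$, by Fedder's criterion \cite{Fed}. Apply (\ref{Finv}) to
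$\Delta=\lambda\divi g$, and let $\lambda$ increase to the threshold.
\end{proof}

The next lemma holds also for wildly ramified and for inseparable extensions.

\begin{lemma}\label{trace}
Let $R\subset S$ be a finite extension of normal domains, flat and of finite type
over $O$. Assume that $\omega_R$ is free, and that $\Hom_R(S,R)=S\tau$. Let $v$ be a
divisorial valuation over $\Spec R$, and $g\in S$ with $\tau(g)\neq0$. Then $v$ has a
divisorial extension $w$ over $\Spec S$ such that
\[
A_{\Spec S}(w)+w(g)\leq A_{\Spec R}(v)+v(\tau(g)).
\]
\end{lemma}

\begin{proof}
We may assume that $v=\ord_E$. Let $D$ be its valuation ring, and $D'$ the integral
closure of $D$ in the fraction field of $S$. It is finite over $D$ by excellence.
Let $\Omega$ generate $\omega_R$. By duality, $\Omega\tau$ generates
$\omega_S=\Hom_R(S,\omega_R)$, and $\omega_{D'}=\Hom_D(D',\omega_D)$.

We may allow $g$ to be a fraction. Multiplying it by a power of a uniformizer of $D$,
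we may assume that the right-hand side is zero. Then $\tau(g)\Omega$ has a simple
pole along $E$. This form is the value of $g\Omega\tau$ at $1$, so
$g\Omega\tau\notin\omega_{D'}$. Hence $g\Omega\tau$ has a pole along some prime $E'$
of $D'$. That is, $A_{\Spec S}(\ord_{E'})+\ord_{E'}(g)\leq0$. Take for $w$ the
multiple of $\ord_{E'}$ which extends $v$.
\end{proof}

\begin{lemma}\label{cone}
Let $B=\bigoplus_{j\geq0}B_j$ be a finitely generated normal graded domain with
$B_0=O$, and let $\cY=\Proj B$ have a geometrically integral generic fiber. Assume
that $\omega_B$ is free on a generator of degree one, and that for each prime of
height one there are homogeneous elements of two consecutive positive degrees
outside it. Then $-K_\cY$ is $\QQ$-Cartier and ample, and $B_j=H^0(\cY,-jK_\cY)$.
Every divisorial valuation $v$ over $\cY$ extends to a divisorial valuation
$\tilde v$ over $\Spec B$, centered at a homogeneous prime not containing $B_+$,
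such that
\[
A_\cY(v)=A_{\Spec B}(\tilde v),\qquad v(\sigma)=\tilde v(\sigma)\quad(\sigma\in B_j).
\]
\end{lemma}

\begin{proof}
Outside a subset of codimension two, $\Spec B$ is the $\mathbb G_m$-bundle over
$\cY$ attached to $\cO(1)$. So the generator of $\omega_B$ identifies $\cO(1)$ with
$\cO(-K_\cY)$, and the first assertions follow. If $\eta$ is a nonzero rational top
form on $\cY$ and $\theta=\eta^{-1}$, then this generator is $\eta\wedge d\theta$, up
to a unit.

Let $v=\ord_E$, and choose $\sigma=h\theta^j\in B_j$, $j>0$, not vanishing at the
center of $v$. Let $\tilde v$ be the Gauss extension of $v$ with
$\tilde v(\theta)=-v(h)/j$. It has the stated center and the stated values on $B$.
It is a monomial valuation with rational weights with respect to $E$ and
$\theta^{\pm1}$, so it is divisorial. Since
$\eta\wedge d\theta=\theta\,\eta\wedge\dlog\theta$, both log discrepancies are equal
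to $\ord_E(\eta)+1-v(h)/j$.
\end{proof}

\para\label{cartier}
Let $L$ be a finitely generated field over $k$, and $\eta$ a nonzero differential
form of top degree of $L$. Using the Cartier operator $C$, we set
$\Phi_\eta(g)=C(g\eta)/\eta$. This map is additive, and
$\Phi_\eta(h^pg)=h\Phi_\eta(g)$. Valuations of $L$ are understood to be real-valued
and trivial on $k$. For a valuation $u$, we define
\[
\wt_\eta(u)=\sup_{\Phi_\eta(g)\neq0}\frac{u(g)-p\,u(\Phi_\eta(g))}{p-1}.
\]
This way of measuring log discrepancies is found in Canton \cite{Can}. We have
$\wt_{h\eta}(u)=\wt_\eta(u)+u(h)$. If $\eta$ is a wedge product of logarithmic
differentials, then $\Phi_\eta(1)=1$, and so $\wt_\eta(u)\geq0$. At the generic point
of a prime divisor $E$, the Cartier operator preserves both the regular forms and
the forms with a logarithmic pole. It follows that
\[
\wt_\eta(\ord_E)=\ord_E(\eta)+1.
\]

The following formula involves the logarithmic different; compare \cite{Tem}.

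\begin{lemma}\label{different}
Let $L/L_0$ be a finite separable extension of finitely generated fields over $k$,
$\eta$ a nonzero top form of $L_0$, and $u_0$ a nontrivial valuation of $L_0$ with
$\wt_\eta(u_0)<\infty$. For an extension $w$ of $u_0$ to $L$, let
$\Tr_w:\hat L_w\to\hat L_0$ be the trace between the completions, and set
\[
d(w)=\inf_{0\neq g\in\hat L_w}\bigl(u_0(\Tr_wg)-w(g)\bigr)\in[0,\infty).
\]
Then $\wt_\eta(w)=\wt_\eta(u_0)+d(w)$.
\end{lemma}

\begin{proof}
Write $\Phi=\Phi_\eta$. It is continuous on $L_0$. If $(e_i)$ is a basis of $L/L_0$,
then so is $(e_i^p)$, and $\Phi(\sum g_ie_i^p)=\sum\Phi(g_i)e_i$ for $g_i\in L_0$. So
$\Phi$ extends continuously to $L\otimes_{L_0}\hat L_0=\prod_w\hat L_w$, and commutes
with the trace. It commutes with multiplication by idempotents. Hence it preserves
each factor, and $\Tr_w\circ\Phi=\Phi\circ\Tr_w$.

We compute the infimum of $u_0(\Tr_w\Phi(g))-w(g)/p$ in two ways. By rescaling $g$,
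either $\Phi(g)$ or $\Tr_w(g)$ can be given any prescribed nonzero value, without
changing $w(\Phi(g))-w(g)/p$ or $u_0(\Tr_wg)-w(g)$, respectively. So the infima for
the two factors of each composite can be approached simultaneously, and
\[
d(w)-\frac{p-1}{p}\wt_\eta(w)=-\frac{p-1}{p}\wt_\eta(u_0)+\frac{d(w)}{p}.\qedhere
\]
\end{proof}

\para\label{key}
We recall two results of valuation theory.

Let $u$ be a valuation of a rational function field $F(x)$, and $Q\in F[x]$ a
nonconstant monic polynomial. The truncation $u_Q\leq u$ on $F[x]$ is defined by
$u_Q(\sum g_iQ^i)=\min_iu(g_iQ^i)$, where $\deg g_i<\deg Q$. By the existence of
complete sets of key polynomials \cite{NS}, for every nonzero $g\in F[x]$ there is a
$Q$ such that $u_Q$ is a valuation and $u_Q(g)=u(g)$. Applying this to a product, we
may ask that $u_Q=u$ on any given finite set of polynomials.

For a valuation $u$ of $L$, let $\rho(u)$ be the sum of its rational rank and the
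transcendence degree of its residue field over $k$. It is at most the transcendence
degree of $L$. If equality holds, then $u$ is monomial with respect to a regular
system of parameters at a point of a smooth model of $L$, by Knaf and Kuhlmann
\cite{KK}.

\begin{proposition}\label{approx}
Let $u$ be a nontrivial valuation of $L$ with $\wt_\eta(u)<\infty$. Let
$h_1,\ldots,h_N\in L^\times$ and $\varepsilon>0$. Then there is a divisorial
valuation $u'$ of $L$ such that $|u'(h_i)-u(h_i)|<\varepsilon$ for all $i$, and
$\wt_\eta(u')<\wt_\eta(u)+\varepsilon$.
\end{proposition}

\begin{proof}
By enlarging the list of the $h_i$, we are free to change $\eta$. Let $n$ be the
transcendence degree of $L$. We use descending induction on $\rho=\rho(u)$.

If $\rho=n$, then $u$ is monomial by (\ref{key}). Complete the parameters to \'etale
coordinates by adding units, and let $\eta$ be the wedge product of their
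logarithmic differentials. Then $\wt_\eta(u)\geq0$. A monomial valuation $u'$ with
nearby rational weights is divisorial and has $\wt_\eta(u')=0$. This settles the
case $\rho=n$.

Let $\rho<n$. Choose $x_1,\ldots,x_\rho$ which realize $\rho(u)$: some have
rationally independent values, and the others have algebraically independent
residues. Let $y_1,\ldots,y_n$ be a separating transcendence basis. We replace $x_i$
by $x_i+\lambda h^py_i$, with $u(h)$ large and $\lambda\in k$ general. Then the
$dx_i$ are linearly independent, and we can extend the $x_i$ to a separating
transcendence basis $x_1,\ldots,x_n$. Set $F=k(x_1,\ldots,x_{n-1})$, $x=x_n$,
$L_0=F(x)$, $u_0=u|_{L_0}$, $\eta=dx_1\wedge\cdots\wedge dx_n$, and $\Phi=\Phi_\eta$.
Note that $\wt_\eta(u_0)\leq\wt_\eta(u)<\infty$.

Let $u_Q$ be a truncation of $u_0$ which is a valuation. It restricts to a Gauss
extension on $F(Q)$, so $\rho(u_Q)=\rho+1$. We claim that
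\begin{equation}\label{trunc}
\wt_\eta(u_Q)\leq\wt_\eta(u_0).
\end{equation}
Indeed, $\Phi$ maps polynomials in $F[x]$ of degree less than $p\deg Q$ to
polynomials of degree less than $\deg Q$. If $\deg g<\deg Q$ and $0\leq i<p$, then
$u_Q$ and $u_0$ therefore agree both on $gQ^{pj+i}$ and on its image
$Q^j\Phi(gQ^i)$. Summing over a $Q$-adic expansion, we get
\[
p\,u_Q(\Phi(h))\geq u_Q(h)-(p-1)\wt_\eta(u_0)
\]
for $h\in F[x]$, and hence for $h\in F(x)$. This is (\ref{trunc}).

It remains to extend a suitable $u_Q$ to $L$. Choose $g_0\in\hat L_u$ with
$u_0(\Tr_ug_0)-u(g_0)<d(u)+\varepsilon/2$. Approximating $(g_0,0,\ldots,0)$ in
$\prod_w\hat L_w$, we find $g\in L$ such that
\[
u_0(\Tr g)-u(g)<d(u)+\varepsilon/2,
\]
and $w(g)>u_0(\Tr g)$ for each extension $w\neq u$ of $u_0$.

For each sufficiently large finite subset $\Sigma$ of $L_0^\times$, choose a
truncation $u_\Sigma$ which is a valuation and agrees with $u_0$ on $\Sigma$. The
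trace is the sum of the local traces. So $u_\Sigma$ has an extension $w_\Sigma$ to
$L$ with
\begin{equation}\label{local}
d(w_\Sigma)+w_\Sigma(g)\leq u_\Sigma(\Tr g)=u_0(\Tr g).
\end{equation}
For $h\in L^\times$ and large $\Sigma$, the Newton polygon of the minimal polynomial
of $h$ over $L_0$ does not depend on $\Sigma$. So $w_\Sigma(h)$ lies in a fixed
finite set. Along an ultrafilter containing all the tails, the $w_\Sigma$ thus
converge to an extension $w$ of $u_0$, and agree with $w$ on any given finite set.
By (\ref{local}) we have $w(g)\leq u_0(\Tr g)$, and so $w=u$.

Hence some nontrivial $w_\Sigma$ agrees with $u$ on $g,h_1,\ldots,h_N$. By
(\ref{local}), $d(w_\Sigma)<d(u)+\varepsilon/2$. By (\ref{trunc}) and
Lemma~\ref{different}, $\wt_\eta(w_\Sigma)<\wt_\eta(u)+\varepsilon/2$. As
$\rho(w_\Sigma)=\rho+1$, the induction hypothesis finishes the proof.
\end{proof}

\para\label{filt}
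A {\em filtration} on a $k$-algebra $T$ is a function $\mu:T\to[0,\infty]$ with
$\mu(0)=\infty$, $\mu(k^\times)=0$, $\mu(g+h)\geq\min(\mu(g),\mu(h))$, and
$\mu(gh)\geq\mu(g)+\mu(h)$. It is {\em homogeneous} if $\mu(g^n)=n\mu(g)$ for
$n\geq1$. For any $\mu$, the function $\hat\mu(g)=\lim_n\mu(g^n)/n$ is a homogeneous
filtration, and $\hat\mu\geq\mu$. If $\mu$ is homogeneous and $\mu(h)<\infty$, then
the increasing limit
\[
\mu_h(g)=\lim_{n\to\infty}\bigl(\mu(gh^n)-n\mu(h)\bigr)
\]
is a homogeneous filtration with $\mu_h\geq\mu$ and $\mu_h(gh)=\mu_h(g)+\mu(h)$.

The next proof combines the conductor argument which extends a Frobenius splitting to
the normalization \cite{BK} with Berkovich's proof that the spectrum of a Banach
ring is not empty \cite{Ber}.

\begin{proposition}\label{valuation}
Let $T$ be a finitely generated $k$-domain with fraction field $L$, and let
$\Phi=\Phi_\eta$ satisfy $\Phi(T)\subset T$. Let $\mu$ be a filtration on $T$ such
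that $\hat\mu(g)<\infty$ for $g\neq0$, and
\begin{equation}\label{stable}
\mu(\Phi(g))\geq\mu(g)/p\qquad(g\in T).
\end{equation}
Then there is a valuation $u$ of $L$ with $u\geq\mu$ on $T$ and $\wt_\eta(u)\leq0$.
\end{proposition}

\begin{proof}
Choose $0\neq c_0\in T$ such that $T[1/c_0]$ is smooth and $\eta$ generates its
canonical module. Then $\Phi$ is surjective on $T[1/c_0]$, and this ring has no
nonzero $\Phi$-stable prime ideal. Replacing $c_0$ by a power, we may assume that
$c_0\in\Phi(T)$. Set $c=c_0^2$. Then $c\in\Phi(c_0^pT)\subset\Phi(cT)$, so
$c\in\Phi^e(T)$ for every $e$. For $h\in T$ we get $ch\in\Phi^e(h^{p^e}T)$. By
(\ref{stable}), it follows that $\mu(ch)\geq\hat\mu(h)$.

Define $\nu(g)=\inf_{h\neq0}(\mu(gh)-\hat\mu(h))$. Then $\nu(c)\geq0$ and
$\nu\leq\mu\leq\hat\mu$. From the definition and the identity $h\Phi(g)=\Phi(h^pg)$,
\[
\nu(gh)\geq\nu(g)+\hat\mu(h),\qquad \nu(\Phi(g))\geq\nu(g)/p.
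\]
Therefore, for $h\neq0$,
\[
\nu(g\Phi(h))\geq\nu(g^ph)/p\geq\nu(g)+\hat\mu(h)/p.
\]
By induction, $\mu(c\,\Phi(h)^n)\geq\nu(c\,\Phi(h)^n)\geq n\hat\mu(h)/p$. Set
$\mu'=(\hat\mu)_c$. Letting $n\to\infty$, we get $\mu'(\Phi(h))\geq\hat\mu(h)/p$.
Applying this to $hc^{pn}$ and letting $n\to\infty$ again, we see that $\mu'$
satisfies (\ref{stable}).

Consider the homogeneous filtrations $u\geq\mu'$ which satisfy (\ref{stable}) and
$u(cg)=u(g)+\hat\mu(c)$ for all $g$. This set contains $\mu'$ and the supremum of
each of its chains. Let $u$ be a maximal element. If $u(h)<\infty$, then $u_h$ also
belongs to the set, because $\Phi(gh^{pn})=h^n\Phi(g)$. So $u_h=u$. Thus
$u(gh)=u(g)+u(h)$ for all $g,h$. The ideal $u^{-1}(\infty)$ is prime, $\Phi$-stable,
and does not contain $c$, so it is zero. Hence $u$ extends to a valuation of $L$. It
satisfies (\ref{stable}) on $L$, which means that $\wt_\eta(u)\leq0$.
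\end{proof}

\section{Fano varieties without K-semistable limits}

\para\label{ring}
If $K$ has characteristic $p$, set $s=\varpi$. Otherwise, assume that $K$ contains a
primitive $p$th root of unity $\zeta$, and set $s=\zeta-1$. We use only that
$0\neq s\in\varpi O$ and $p\in s^{p-1}O$. These properties persist in every extension
of $O$.

Let $S$ be the graded polynomial ring over $O$ in the following variables.
\[
\begin{array}{c|cccccc}
 & z & x_i & y_i & t_i & t'_i & b_i\\ \hline
\text{number} & 1 & 2p & 2p & 15p-12 & 11 & 38p+1\\
\text{weight} & 10 & 10 & 20 & 10 & 11 & 220p
\end{array}
\]
There are $57p+1$ variables. Set $W=\Spec S$ and $M=220p$, and define
\[
\xi_i=zx_i-sy_i,\qquad R_K=K[z^p,x,\xi,t,t',b],\qquad R=S\cap R_K.
\]
Then $R_K=R[1/\varpi]$ is a graded polynomial ring. The weights of its variables add
up to
\begin{equation}\label{sum}
70p+10(15p-12)+121+(38p+1)M=1+(38p+2)M.
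\end{equation}
The ring $S[1/\varpi]$ is free over $R_K$ with basis $1,z,\ldots,z^{p-1}$. For
$g\in S[1/\varpi]$, let $\tau(g)$ be $s^{p-1}$ times the coefficient of $z^{p-1}$ in
this basis. Since $y_i=(zx_i-\xi_i)/s$, we have
\begin{equation}\label{tau}
\tau(y_i^{p-1})=x_i^{p-1}.
\end{equation}

In characteristic $p$, $R$ is the ring of invariants of $\alpha_p$, acting through
the derivation $s\,\partial/\partial z+\sum x_i\,\partial/\partial y_i$. In mixed
characteristic, it is the ring of invariants of $\ZZ/p\ZZ$, acting by
$z\mapsto\zeta z$ and $y_i\mapsto y_i+zx_i$.

\begin{lemma}\label{invariants}
\begin{enumerate}
\item[\rm(1)] $R$ is a finitely generated factorial $O$-algebra, $S$ is finite over
$R$, and $\bar R$ is a subring of $\bar S$.
\item[\rm(2)] $\omega_R$ is free on a generator of degree $1+(38p+2)M$.
\item[\rm(3)] $\Hom_R(S,R)=S\tau$.
\item[\rm(4)] $z\in\bar R[1/x_i]$ for each $i$, but $z\notin\bar R[1/(t_1t'_1)]$.
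\end{enumerate}
\end{lemma}

\begin{proof}
(1), (2). As $p\in s^{p-1}O$, the element
\[
N_i=\frac{z^px_i^p-\xi_i^p}{s^p}=\sum_{j=1}^p\binom pj s^{j-p}y_i^j\xi_i^{p-j}
\]
lies in $R$. It is monic of degree $p$ in $y_i$ over $O[\xi_i]$. So $S$, and hence
$R$, is finite over $O[z^p,x,\xi,N,t,t',b]$. We have $R\cap\varpi S=\varpi R$. Thus
$\bar R\subset\bar S$, and $\varpi$ is a prime element of $R$. Since $R[1/\varpi]$ is
factorial, so is $R$. In particular $\omega_R$ is free. It is generated by a scalar
multiple of the standard volume form of $R_K$, whose degree is (\ref{sum}).

(3). Set $y'_i=y_i-x_iy_1/x_1=(x_i\xi_1/x_1-\xi_i)/s$ for $i\geq2$, and
\[
R'=O[x,x_1^{-1},\xi_1,N_1,y'_2,\ldots,y'_{2p},t,t',b].
\]
Since $z=(\xi_1+sy_1)/x_1$, the ring $S[1/x_1]$ is free over $R'$ with basis
$1,y_1,\ldots,y_1^{p-1}$. Also $R'[1/\varpi]=R_K[1/x_1]$. Hence $R'=R[1/x_1]$. So
$\Hom_R(S,R)[1/x_1]$ is generated by the functional which takes the coefficient of
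$y_1^{p-1}$. Evaluating on $1,z,\ldots,z^{p-1}$, we see that this functional is
$x_1^{1-p}\tau$. Clearly $\tau$ generates $\Hom_R(S,R)[1/\varpi]$. The ideal
$(\varpi,x_1)$ has height two and $\Hom_R(S,R)$ is reflexive, so (3) follows.

(4). Modulo $\varpi$ we have $z=\xi_i/x_i$. Now give the $x_i$ and the $y_i$ degree
one, and all the other variables degree zero. Then $R$ is a graded subring of $S$,
and its component of degree zero is $O[z^p,t,t',b]$. So $z(t_1t'_1)^n\notin\bar R$
for every $n$.
\end{proof}

\para
Let $m=2$ if $p$ is odd, and $m=3$ if $p=2$. Set
\[
\kappa=\frac{m(38p+2)}{m-1},\qquad d=\kappa M.
\]
Then $\kappa$ is an integer divisible by $m$, and $\kappa>57p$.

\begin{lemma}\label{branch}
There is an $f\in R_d$ with the following properties.
\begin{enumerate}
\item[\rm(1)] $(\bar f\,x_1\cdots x_{2p})^{p-1}\notin\fm_P^{[p]}$ for every closed
point $P\neq0$ of $W_0$.
\item[\rm(2)] $\bar f$ is not an $m$th power in $\bar S$.
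\item[\rm(3)] The hypersurface $f=0$ in $\Spec R_K$ is smooth away from the origin.
\end{enumerate}
\end{lemma}

\begin{proof}
The $19p$ elements $z^p,x_i,N_i,t_i,t'_i$ have degrees dividing $M$. Let
$Z_1,\ldots,Z_{19p}\in R_M$ be their powers of degree $M$. They do not involve the
$b_i$, and the origin is the only common zero of the $Z_i$ and the $b_i$ on $W_0$.

Regard the $Z_i$ as variables for a moment, and let $G(Z,b)$ be a general form of
degree $\kappa$ over $k$. We claim that at each nonzero point one of the following
holds:
\begin{enumerate}
\item[(a)] $G$ or some $\partial G/\partial b_i$ does not vanish;
\item[(b)] for some $i\leq19p$, the restriction of $G$ to the
$(b_{2i-1},b_{2i})$-plane through the point has a node there.
\end{enumerate}
At the points with $Z=0$, (a) holds because $G(0,b)$ defines a smooth hypersurface.
At a point with $Z\neq0$, the $2$-jet of $G$ in the variables $b$ can be arbitrary.
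The failure of (a) and (b) then imposes $1+(38p+1)+19p$ independent conditions on
$G$, the last $19p$ being the vanishing of discriminants. This number exceeds the
dimension $57p$ of the projective space, and the claim follows.

Let $f\in R_d$ be any lift of $G(\bar Z,b)$. Then (2) holds, as $G(0,b)$ is
squarefree. Let $P\neq0$ be a closed point of $W_0$. Smooth and nodal hypersurfaces
are $F$-pure. So by the claim, the expansion of $\bar f^{\,p-1}$ at $P$ contains a
monomial in the $b_i-b_i(P)$ alone, with all exponents less than $p$. This gives (1).

The sheaf $\cO(M)$ is ample and invertible on the toric variety $\Proj R_K$ of
dimension $57p$. So $\cO(d)$ is very ample \cite{EW}. By Bertini's theorem, a general
member meets each torus orbit transversally. Each torus orbit of
$\Spec R_K\setminus\{0\}$ is smooth over its image in $\Proj R_K$, so a general
element of $R_d\otimes K$ satisfies (3). The lifts of $G(\bar Z,b)$ are Zariski dense
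in $R_d\otimes K$, and we can choose $f$ among them satisfying (3).
\end{proof}

\para\label{model}
Fix such an $f$. With a new variable $y_0$ of weight $d/m$, we set
\[
B=R[y_0]/(y_0^m-f),\qquad \cY=\Proj B,\qquad Y=\cY_K.
\]
By Lemma~\ref{branch}(3), $Y$ is a quasi-smooth weighted hypersurface of dimension
$57p$. For an extension $O\subset O'$, we keep the same $s$ and $f$. By flatness,
the formation of $R$ and $B$ commutes with this base change, and the properties in
Lemma~\ref{branch} are preserved. So the results below apply also to $\cY_{O'}$.

\begin{lemma}\label{fano}
$\cY$ is normal, $-K_\cY$ is $\QQ$-Cartier and ample, and $B_j=H^0(\cY,-jK_\cY)$.
The special fiber $\cY_0$ is integral, and is not $S_2$.
\end{lemma}

\begin{proof}
The element $f$ is squarefree in the factorial ring $R$, and $m$ is invertible. So
$B$ is a normal domain. If $\Omega$ generates $\omega_R$, then $\Omega/y_0^{m-1}$
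generates $\omega_B$. Its degree is $1+(38p+2)M-(m-1)d/m=1$. The ideals $(t_1,t_2)$
and $(t'_1,t'_2)$ of $B$ have height two, and are generated in degrees $10$ and $11$.
So Lemma~\ref{cone} applies.

By Lemma~\ref{branch}(2), $\bar B\subset\bar S[y_0]/(y_0^m-\bar f)$ is a domain.
Consider the rational function $z(t_1/t'_1)^{10}$ on the chart $t_1t'_1\neq0$ of
$\cY_0$. By Lemma~\ref{invariants}(4), it is regular outside the locus
$x_1=\cdots=x_{2p}=0$, which has codimension $2p$. If $\cY_0$ were $S_2$, then we
would have $z\in\bar B[1/(t_1t'_1)]$. Since $\bar B$ is free over $\bar R$ with basis
$1,y_0,\ldots,y_0^{m-1}$, this would give $z\in\bar R[1/(t_1t'_1)]$, a contradiction.
\end{proof}

\begin{proposition}\label{estimate}
Let $v$ be a divisorial valuation over $\cY$ which is not a multiple of
$\ord_{\cY_0}$. Then $A_{\cY,\cY_0}(v)>0$, and for
$\sigma\in B_j\setminus\varpi B_j$ we have
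\[
v(\sigma)\leq\frac{9j}{10}\,A_{\cY,\cY_0}(v).
\]
\end{proposition}

\begin{proof}
We extend $v$ to $B$ as in Lemma~\ref{cone}, and write $v$ also for its restriction
to $R$. The cover $\Spec B\to\Spec R$ is cyclic of order prime to $p$, so it is tame
along every divisorial valuation. The Hurwitz formula \cite[section~2.3]{Kol1} gives
\[
A_{\cY,\cY_0}(v)=A_{\Spec R}(v)-v(\varpi)-\Bigl(1-\frac1m\Bigr)v(f).
\]
Choose $i$ such that $v(x_i)$ is minimal, and apply Lemma~\ref{trace} to
$g=y_i^{p-1}$. By (\ref{tau}), we obtain an extension $w$ of $v$ to $S$ with
\[
A_{\Spec R}(v)\geq A_W(w)-(p-1)v(x_i)\geq A_W(w)-\frac12\,w(x_1\cdots x_{2p}).
\]
The center of $w$ lies over a homogeneous prime of $R$ not containing $R_+$. So it
is a homogeneous prime of $S$ not containing $S_+$. As $\Proj S$ is proper over $O$,
the center contains a closed point $P\neq0$ of $W_0$. By Lemma~\ref{smooth}(2) and
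Lemma~\ref{branch}(1), $w(fx_1\cdots x_{2p})\leq A_{W,W_0}(w)$. Therefore
\begin{equation}\label{lower}
A_{\cY,\cY_0}(v)\geq A_{W,W_0}(w)-\Bigl(1-\frac1m\Bigr)w(fx_1\cdots x_{2p})
\geq\frac1m\,A_{W,W_0}(w).
\end{equation}
Since $\varpi$ is prime in each of $R$, $S$ and $B$, the valuation $w$ is not a
multiple of $\ord_{W_0}$. So the right-hand side is positive.

Let $h\in R_{mj}$ be the norm of $\sigma$. Then $\sigma$ divides $h$ in $B$, and
$\bar h\neq0$ because $\bar B$ is a domain. Each variable of $S$ has weight at least
$10$, so $h$ has total degree at most $mj/10$. By Lemma~\ref{smooth}(1) and
(\ref{lower}),
\[
v(\sigma)\leq w(h)\leq\frac{mj}{10}A_{W,W_0}(w)\leq\frac{m^2j}{10}A_{\cY,\cY_0}(v).
\]
As $m\leq3$, we are done.
\end{proof}

\para
Let $\cY'$ be another Fano model of $Y$, and $0\neq\sigma\in H^0(Y,-jK_Y)$ with
$j>0$. We may regard $\sigma$ as a rational section of $-jK_\cY$ or of $-jK_{\cY'}$.
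We write $\ord_E(\sigma)$ and $\ord'_E(\sigma)$ for the two resulting orders along a
divisor $E$. Then
\begin{equation}\label{compare}
A_{\cY,\cY_0}(E)-\frac{\ord_E(\sigma)}j=A_{\cY',\cY'_0}(E)-\frac{\ord'_E(\sigma)}j.
\end{equation}
Indeed, both sides are $1-\ord_E(\varpi)$ plus $1/j$ times the order of the
pluricanonical form $\sigma^{-1}$ along $E$. We set $v_0=\ord_{\cY_0}$.

\begin{lemma}\label{other}
Let $\cY'$ be a Fano model of $Y$ with reduced special fiber, which is not
isomorphic to $\cY$ as a model. Then $\cY'$ is not locally stable. If $\cY'_0$ is
integral, then there is a $\gamma>0$ such that $v_0(\sigma)\geq\gamma j$ for all
$j\geq0$ and all $\sigma\in H^0(\cY',-jK_{\cY'})$.
\end{lemma}

\begin{proof}
Two Fano models which are isomorphic in codimension one have the same anticanonical
ring, and so are isomorphic. Hence $\cY'_0$ has a component $E$ with
$\ord_E\neq v_0$. By Proposition~\ref{estimate}, $\gamma=A_{\cY,\cY_0}(E)/10$ is
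positive.

Let $\sigma\in H^0(\cY',-jK_{\cY'})$ with $j>0$ and $\ord'_E(\sigma)=0$. Write
$\sigma=\varpi^{v_0(\sigma)}\sigma_0$, where $\sigma_0\in B_j\setminus\varpi B_j$.
The right-hand side of (\ref{compare}) is zero. So by Proposition~\ref{estimate},
\[
10\gamma j=\ord_E(\sigma)=v_0(\sigma)+\ord_E(\sigma_0)\leq v_0(\sigma)+9\gamma j.
\]
Thus $v_0(\sigma)\geq\gamma j$. If $\cY'_0=E$, then every nonzero section of positive
degree is a nonnegative power of $\varpi$ times such a $\sigma$. This proves the last
assertion.

For the first, take $j$ such that $-jK_{\cY'}$ is very ample. Choose $\sigma$ which
vanishes neither along $E$ nor at the center of $v_0$ on $\cY'$. Applying
(\ref{compare}) to the divisor $\cY_0$, we get
$A_{\cY',\cY'_0}(v_0)=-v_0(\sigma)/j<0$.
\end{proof}

\begin{theorem}\label{main}
Let $O$ be as in {\rm(\ref{ring})}, and $Y$ as in {\rm(\ref{model})}. Then $Y$ is a
Fano variety, and the following hold for every extension $O\subset O'$ with fraction
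field $K'$.
\begin{enumerate}
\item[\rm(1)] $\alpha(Y_{\bar K})\geq 10/9$. In particular, $Y$ is K-stable.
\item[\rm(2)] $Y_{K'}$ has exactly one locally stable Fano model over $O'$. Its
special fiber is integral, but does not satisfy Serre's condition $S_2$.
\item[\rm(3)] If $K$ has characteristic $p$, then no Fano model of $Y_{K'}$ has a
normal log canonical special fiber.
\end{enumerate}
\end{theorem}

\para
We prove (1) and (2). A section of $-jK_Y$ over $\bar K$ and a divisor over
$Y_{\bar K}$, together with a model on which the divisor appears, are defined over a
finite extension of $K$. Applying Proposition~\ref{estimate} over that extension, we
see that $Y_{\bar K}$ is klt and $\alpha(Y_{\bar K})\geq10/9$. So (1) follows from
(\ref{alpha}).

By (\ref{model}), we may assume from now on that $O'=O$. The model $\cY$ is locally
stable by Proposition~\ref{estimate}. A locally stable model has a reduced special
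fiber, so (2) follows from Lemma~\ref{other} and Lemma~\ref{fano}.

\para
We prove (3). Here $O\cong k[[\varpi]]$. Let $\cY'$ be a Fano model whose special
fiber $X$ is normal. Then $X$ is connected, hence integral, and $\cY'$ is not
isomorphic to $\cY$. Let $\gamma>0$ be as in Lemma~\ref{other}. We shall show that
$X$ is not log canonical.

Let $\eta$ be a rational top form on $Y$ which generates $\omega_{\cY'}$ at the
generic point of $X$, and set $\theta=\eta^{-1}$. We regard both $B$ and
$B'=\bigoplus_{j\geq0}H^0(\cY',-jK_{\cY'})$ as subrings of $K(Y)(\theta)$. Then
$T=B'/\varpi B'$ is a finitely generated graded domain. Its fraction field is
$k(X)(\bar\theta)$, since $\cO(-jK_{\cY'})$ is globally generated for all large $j$.
We extend $v_0$ to $K(Y)(\theta)$ as the $\varpi$-adic valuation of $B$.

The relative form $\Omega=\eta\wedge d\theta$ does not change if $\eta$ is replaced
by $h\eta$ and $\theta$ by $\theta/h$. Let $\Phi$ be the operator on $K(Y)(\theta)$
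defined as in (\ref{cartier}) by the absolute top form $\Omega\wedge\dlog\varpi$.

The smooth locus $U$ of $\cY'\to\Spec O$ has a complement of codimension at least
two. So $B'$ is the ring of functions on the $\mathbb G_m$-bundle
$\Spec_U\bigoplus_{j\in\ZZ}\omega_U^{-j}$. This bundle is smooth over $O$, and
$\Omega$ is a nowhere vanishing relative volume form on it. The Cartier operator
preserves the regular forms and the forms with a logarithmic pole along $\varpi=0$,
and commutes with the residue. Hence $\Phi$ preserves $B'$ and $\varpi B'$, and
induces $\Phi_{\bar\Omega}$ on $T$.

The same argument applies to $\cY$, whose special fiber is reduced. So $\Phi$
preserves $B$ and $\varpi B$. Since $\Phi(\varpi^pg)=\varpi\Phi(g)$, it follows that
\begin{equation}\label{v0}
v_0(\Phi(g))\geq v_0(g)/p.
\end{equation}

\para
By Lemma~\ref{other}, $v_0\geq0$ on $B'$. For $\bar g\in T$, we set
\[
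\mu(\bar g)=\sup\{v_0(g)\mid g\in B'\text{ is a lift of }\bar g\}.
\]
As $B$ is finitely generated, there is an integer $e\geq0$ with
$\varpi^{ej}B_j\subset B'_j$ for all $j$. So
\[
\gamma j\leq v_0(\sigma)\leq ej\qquad(\sigma\in B'_j\setminus\varpi B'_j).
\]
The value of $v_0$ on an element is the minimum of its values on the homogeneous
components. Thus $\mu(\bar g)\leq ej$ if $\bar g$ has a nonzero component of degree
$j$. It follows that $\mu$ is a filtration, that $\hat\mu$ is finite on
$T\setminus\{0\}$, and that $\mu\geq\gamma j$ on $T_j$. By (\ref{v0}), $\mu$
satisfies (\ref{stable}). So Proposition~\ref{valuation} gives a valuation $u$ of
$k(X)(\bar\theta)$ with
\[
\wt_{\bar\Omega}(u)\leq0,\qquad u\geq\gamma j\ \text{ on }T_j.
\]

Let $u_X$ be its restriction to $k(X)$. The operator attached to
$\bar\eta\wedge\dlog\bar\theta=\bar\Omega/\bar\theta$ restricts to $\Phi_{\bar\eta}$
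on $k(X)$. Hence
\[
\wt_{\bar\eta}(u_X)\leq\wt_{\bar\Omega}(u)-u(\bar\theta)\leq-u(\bar\theta).
\]
Take $j>0$ such that $-jK_{\cY'}$ is very ample. As $X$ is normal, its restriction
to $X$ is $-jK_X$. Let $h_1\bar\theta^j,\ldots,h_N\bar\theta^j\in T_j$ be nonzero
sections which generate this line bundle. For a valuation $w$ of $k(X)$, set
\[
a(w)=\wt_{\bar\eta}(w)-\frac1j\min_i w(h_i).
\]
If $w(h_i)$ is minimal, then $\bar\eta^{\,j}/h_i$ generates $\cO(jK_X)$ at the center
of $w$. So $a(w)=A_X(w)$ when $w$ is divisorial, by (\ref{cartier}).

On the other hand, $u_X(h_i)\geq\gamma j-ju(\bar\theta)$, and so
$a(u_X)\leq-\gamma$. In particular, $u_X$ is nontrivial. By
Proposition~\ref{approx}, there is a divisorial valuation $w$ over $X$ with
$A_X(w)=a(w)<0$. Thus $X$ is not log canonical, and the proof of
Theorem~\ref{main} is complete.\qed

\begin{corollary}\label{moduli}
Let $k$ be an algebraically closed field of characteristic $p>0$. The moduli functor
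of $\QQ$-Gorenstein families of K-semistable Fano varieties of dimension $57p$ over
$k$ does not satisfy the existence part of the valuative criterion of properness,
even if arbitrary extensions of discrete valuation rings are allowed. In particular,
for some volume it has no proper good or adequate moduli space. The same holds over
$\ZZ$.
\end{corollary}

\begin{proof}
Let $Y$ be the K-stable Fano variety over $k((\varpi))$ given by
Theorem~\ref{main}. Suppose that it extends to such a family over a discrete
valuation ring dominating $k[[\varpi]]$. After a further base change, the ring is
complete and its residue field is algebraically closed. The family is then a Fano
model whose special fiber is normal and klt. This contradicts
Theorem~\ref{main}(3). The assertion on moduli spaces follows, because the morphism
from a stack to its good or adequate moduli space is universally closed.
\end{proof}

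\begin{corollary}
For every prime number $p$, there are a number field $F$, a prime $\mathfrak p$ of
$F$ above $p$, and a quasi-smooth Fano weighted hypersurface $Y$ over $F$ with the
following properties.
\begin{enumerate}
\item[\rm(1)] The complex orbifold $Y_{\mathbb C}$ has a K\"ahler--Einstein metric.
\item[\rm(2)] Over no finite extension of $F$ does $Y$ have a locally stable Fano
model with normal special fiber at a prime above $\mathfrak p$.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $K$ be the completion of the maximal unramified extension of $\QQ_p(\zeta)$. The
algebraic numbers are dense in $K$, and the conditions of Lemma~\ref{branch} are open
in the $\varpi$-adic topology. So we may choose $f$, as a polynomial in the variables
of $R_K$, with coefficients in a number field $F\subset K$. Let $\mathfrak p$ be the
prime determined by this inclusion.

The $\alpha$-invariant does not change under extensions of algebraically closed
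fields of characteristic zero. So (1) follows from Theorem~\ref{main}(1) and the
orbifold version of Tian's criterion \cite{DK}. Local stability and normality of the
special fiber are preserved on passing to the completed strict henselization. So (2)
follows from Theorem~\ref{main}(2).
\end{proof}

\end{document}
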